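\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\DeclareMathOperator{\Conv}{Conv}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}

\title{Many Empty Monochromatic Simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every two-colored set of $n$ points in general position in $\R^d$, $d\ge2$, spans $\Omega(n^d)$ empty monochromatic $d$-simplices. This is optimal. The previous bound was $\Omega(n^{d-2/3})$, and the case $d=2$ settles a conjecture of Aichholzer et al. For $k$ colors, $3\le k\le d$, we raise the lower bound from $\Omega(n^{d-k+1+2^{-d}})$ to $\Omega(n^{d-1})$. We also obtain $\Omega(n^{d-O(\log k)})$ for up to $2^{\Omega(d)}$ colors, where even one such simplex was known to exist only for $k\le d+1$.

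One of our tools shows that every large set of $n$ points in general position in $\R^d$ has a triangulation with $2^{\Omega(d)}n$ simplices.
\end{abstract}

\section{Introduction}

Let $S$ be a set of $n$ points in $\R^d$ in general position, so that no hyperplane contains $d+1$ of them, and let $S$ be partitioned into $k$ color classes. A $d$-simplex with vertices in $S$ is \emph{empty} if no point of $S$ lies in its interior. It is \emph{monochromatic} if all its vertices have one color. We write $M(S)$ for the number of empty monochromatic $d$-simplices, and ask how small $M(S)$ can be.

Without colors the answer is $\Theta(n^d)$, by results of Katchalski and Meir~\cite{KM} and of B\'ar\'any and F\"uredi~\cite{BF}. In particular $O(n^d)$ is an upper bound for every $k$.

In the plane, three colors can avoid empty monochromatic triangles altogether~\cite{DHKS}. For two colors, Aichholzer et al.~\cite{A09} found $\Omega(n^{5/4})$ such triangles and conjectured that there are quadratically many. Pach and T\'oth~\cite{PT} proved $\Omega(n^{4/3})$, which is still the record according to~\cite{B26}. For the related problem of counting empty convex pentagons, Astudillo-Marb\'an and Sol\'e-Pi~\cite{AS} recently reached $\Omega(n^{20/11})$.

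The work closest to ours is that of Aichholzer, Fabila-Monroy, Hackl, Huemer and Urrutia~\cite{A14}, who treated all dimensions. Table~\ref{tab} compares their bounds with ours. They also showed that for $d\ge3$ there is always a triangulation with $dn+\Omega(\log n)$ simplices, a bound that remains in use~\cite{Sob}. Theorem~\ref{thm:tri} replaces the coefficient $d$ by one that is exponential in $d$.

\begin{table}[htb]
\centering
\begin{tabular}{r|c|c}
colors & bound of \cite{A14} & this paper\\ \hline
\rule{0pt}{3ex}$k=2$ & $\Omega(n^{d-2/3})$ & $\Theta(n^d)$ (Thm~\ref{thm:two})\\
$3\le k\le d$ & $\Omega(n^{d-k+1+2^{-d}})$ & $\Omega(n^{d-1})$ (Thm~\ref{thm:kd})\\
$k\le c'_jd^{\,j}$ & $*$ & $\Omega(n^{d-j})$ (Thm~\ref{thm:many})\\
$k\le 2^{j/2}/(j+1)$, \ $j\le(d+1)/7$ & $*$ & $\Omega(n^{d-j})$ (Thm~\ref{thm:many})
\end{tabular}
\caption{The minimum of $M(S)$. Here $c'_j>0$ depends only on $j$. $*$~Beyond $d$ colors, \cite{A14} gives $\Omega(n)$ for $k=d+1\ge4$ and no bound for $k\ge d+2$.}
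\label{tab}
\end{table}

As in~\cite{A14}, we start from the cyclic order of the points around $d-1$ points of one color. For three or more colors we extend the simplices given by this order to a large triangulation. For two colors we argue by contradiction. If $M(S)=o(n^d)$, then the dual hyperplane arrangement looks like a cubical grid almost everywhere. The grids force many long convex chains, and the Crossing Lemma leaves no room for them.

Section~\ref{sec:prelim} fixes notation and lists the known results that we use. Section~\ref{sec:tri} constructs large triangulations, and Section~\ref{sec:grid} proves the grid structure. Section~\ref{sec:k} derives the bounds for $k$ colors from Section~\ref{sec:tri}, and Section~\ref{sec:two} derives the bound for two colors from Section~\ref{sec:grid}.

\section{Preliminaries}\label{sec:prelim}

The dimension $d\ge2$ and the number of colors are constants, and $n$ is large. When there are two colors we call them red and blue.

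\subsection{Projections and Duality}

Put $\hat y=(y,1)\in\R^{d+1}$. A \emph{ridge} is a set $\rho$ of $d-1$ points of $S$. Projecting along its affine hull onto a plane sends $\rho$ to the origin and orders the other points cyclically \emph{around $\rho$}. The preimage of an angle at the origin is a \emph{wedge}.

Let $Q\subset S$ have $d-2$ points. The \emph{projection from $Q$} reduces $\hat y$ modulo the span of $\{\hat q:q\in Q\}$ and normalizes the result. It maps $S\setminus Q$ to the sphere $\Sph^2$, with no three images on a great circle. Triangles and convex hulls on $\Sph^2$ are meant in the spherical sense. A \emph{lune} is an intersection of two hemispheres, and its preimage is convex. If the images of $a,b,c$ span an empty triangle, then $Q\cup\{a,b,c\}$ spans an empty simplex.

We regard $\phi\in\Sph^d$ as an oriented hyperplane, and call $y$ \emph{positive} or \emph{negative} at $\phi$ according to the sign of $\langle\phi,\hat y\rangle$. Each $y\in S$ defines the great sphere $\langle\phi,\hat y\rangle=0$, which we also denote by $y$. These spheres form the \emph{dual arrangement}, which is simple. Its vertices are the oriented hyperplanes through $d$ points of $S$, and a vertex is \emph{red} if these points are red. Moving along the circle common to the spheres of a ridge rotates a hyperplane about that ridge. The section of the arrangement by the $2$-sphere common to the spheres of $Q$ is the dual arrangement of the projection from~$Q$.

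A red vertex is the center of an \emph{$L$-grid} if there are points $v_i(s)$, for $1\le i\le d$ and $|s|\le L$, with the following properties.
\begin{itemize}
\item Around the vertex, the arrangement is combinatorially the box $[-L,L]^d$ cut into unit cubes, with the vertex at the origin.
\item The sphere $v_i(s)$ plays the role of the hyperplane $x_i=s$ and is positive where $x_i<s$.
\item The point $v_i(s)$ is red for even $s$ and blue for odd $s$.
\end{itemize}

\subsection{Known Results}

A \emph{triangulation} of a point set uses all its points as vertices. Suppose that the points are lifted to heights, and that some lower facets of the lifted set contain exactly $d+1$ points. A small generic perturbation of the heights gives a triangulation of the convex hull that contains the corresponding simplices~\cite{DRS}. Points that are missed can then be inserted without decreasing the number of simplices.

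The following four results can be found in~\cite{Mat}.
\begin{itemize}
\item \emph{Upper Bound Theorem.} The convex hull of $n$ points in $\R^d$ has $O(n^{\lfloor d/2\rfloor})$ facets.
\item \emph{First Selection Lemma.} Given $N$ points in general position in $\R^{j-1}$, with $N$ large, some point lies in the interior of $\Omega_j(N^j)$ of the simplices that they span.
\item \emph{Crossing Lemma.} A drawing of a simple graph with $n$ vertices and $E\ge4n$ edges has $\Omega(E^3/n^2)$ crossings.
\item \emph{Zone Theorem.} In an arrangement of $N$ lines, or of $N$ great circles, the faces met by one further line, or great circle, have $O(N)$ sides in total.
\end{itemize}

\begin{theorem}[Forster~\cite{For}]\label{thm:forster}
Let $N\ge j$ vectors in $\R^j$ be given, any $j$ of them linearly independent. An invertible linear map followed by normalization turns them into unit vectors $u_i$ with $\sum_iu_iu_i^T=\frac Nj\,\mathrm{Id}$.
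\end{theorem}

We also need a standard form of Poincar\'e recurrence.

\begin{lemma}\label{lem:rec}
Let $T$ be a measure-preserving bijection of a probability space, and let $f$ be a measurable real function. For almost every $\omega$ there are infinitely many $s>0$ with $f(T^s\omega)\ge f(\omega)$.
\end{lemma}

\begin{proof}
Let $A$ be the set of those $\omega$ for which there is no such $s$. Apply Poincar\'e recurrence to the sets $A\cap f^{-1}(I)$, where $I$ is a rational interval. Almost every $\omega\in A$ returns to $A$ with values of $f$ arbitrarily close to $f(\omega)$. But the values at successive returns to $A$ decrease strictly. So $A$ is null, and almost every orbit avoids it.
\end{proof}

\section{Results on Triangulations}\label{sec:tri}

\subsection{Large Triangulations}

We first show that a few points beyond a simplex already allow a large triangulation. We use the well-known description of lower facets by Gale duality~\cite{DRS}.

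\begin{lemma}\label{lem:gale}
For every $j\ge1$ there is $c_j>0$ such that the following holds for all $d$. Any $N=d+1+j$ points in general position in $\R^d$ have a generic lifting with at least
\[ t(d,j):=\max\Big\{\Big(\frac N{4j}\Big)^{j/2},\ c_jd^{\,j}\Big\} \]
lower facets. In particular they have a triangulation of at least this size.
\end{lemma}

\begin{proof}
Choose $u_1,\dots,u_N\in\R^j$ such that the kernel of the surjection $h\mapsto\sum h_iu_i$ consists of the height vectors given by affine functions. By general position, any $j$ of the $u_i$ are independent. Suppose that $w=\sum h_iu_i$ lies in the interior of the cone $K_I$ spanned by $\{u_i:i\in I\}$, where $|I|=j$. Then $h$ is an affine function plus a vector that is positive on $I$ and zero elsewhere. So the points outside $I$ span a lower facet. It therefore suffices to find a vector $w$ interior to many of the cones.

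Normalize the $u_i$ by Theorem~\ref{thm:forster}, and let $U_I$ be the matrix with columns $u_i$, $i\in I$. Then $\|U_Ix\|^2\le\frac Nj\|x\|^2$. A standard Gaussian vector $w$ lies in $K_I$ with probability
\[ \frac{|\det U_I|}{(2\pi)^{j/2}}\int_{x\ge0}e^{-\|U_Ix\|^2/2}\,dx\ \ge\ |\det U_I|\Big(\frac j{4N}\Big)^{j/2}. \]
Since $|\det U_I|\le1$, the Cauchy--Binet formula gives $\sum_I|\det U_I|\ge\sum_I(\det U_I)^2=(N/j)^j$. So the expected number of cones containing $w$ is at least $(N/4j)^{j/2}$.

For the second bound, take an open half-space that contains at least $N/2$ of the $u_i$. Rescale these vectors into an affine hyperplane and apply the First Selection Lemma. Small $d$ is covered by decreasing $c_j$.
\end{proof}

\begin{theorem}\label{thm:tri}
Let $d\ge6$ and $j=\lfloor(d+1)/7\rfloor$. Every set of $n$ points in general position in $\R^d$ has a triangulation with at least $2^{j/2}\lfloor n/(d+1+j)\rfloor$ simplices.
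\end{theorem}

\begin{proof}
Cut the set by parallel hyperplanes into groups of $N=d+1+j\ge8j$ points and one smaller remainder. Take a convex piecewise linear function that breaks exactly along these hyperplanes. On each group, add a small multiple of the heights from Lemma~\ref{lem:gale}. The lower facets of each group, at least $2^{j/2}$ in number, are lower facets of the whole set.
\end{proof}

\subsection{Triangulations Around a Ridge}

Let $R$ be a set of $r\ge d+1$ points in general position in $\R^d$. For $Q\subset R$ with $|Q|=d-2$, let $h(Q)$ be the number of facets of $\Conv(R)$ that contain $Q$.

\begin{lemma}\label{lem:ridge}
For every ridge $\rho\subset R$ there is a triangulation of $R$ in which at least
\[ d(r-d-1)-\sum_{v\in\rho}h(\rho\setminus\{v\}) \]
simplices have $d-2$ or more vertices in $\rho$.
\end{lemma}

\begin{proof}
Let $\pi$ be the projection along $\rho$, and lift each $y\in R$ to the height $\|\pi(y)\|$. Suppose that $a,a'$ are consecutive around $\rho$, at an angle less than a half-turn. The linear function that agrees with the norm at $\pi(a)$ and $\pi(a')$ is smaller than the norm at all other points of $\pi(R\setminus\rho)$. So $\rho\cup\{a,a'\}$ spans a lower facet. There are $r-d$ or $r-d+1$ such simplices, and they use every point of $R$. Extend them to a triangulation.

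Fix $v\in\rho$ and put $Q=\rho\setminus\{v\}$. In the projection from $Q$, the simplices containing $Q$ give a triangulation with all $r-d+2$ images as vertices. It covers either the whole sphere or a convex polygon with $h(Q)$ sides. By Euler's formula it has at least $2r-2d-h(Q)$ triangles. Hence at least $r-d-1-h(Q)$ simplices contain $Q$ but not $v$. Add these numbers for the $d-1$ choices of $v$ to the number of simplices containing $\rho$.
\end{proof}

\section{The Discrepancy and Grid Lemmas}\label{sec:grid}

In this section there are two colors. The \emph{discrepancy} of a region is the absolute difference between its numbers of red and blue points.

\subsection{Discrepancy Lemma}

The following lemma is essentially from~\cite{A09,A14}.

\begin{lemma}\label{lem:disc}
If a convex set has discrepancy $\Delta\ge2d$, then $M(S)=\Omega(\Delta^d)$.
\end{lemma}

\begin{proof}
Say that red is in the majority, with $r\ge\Delta$ points in the set. For each ridge among these points, the cyclic order gives at least $r-d$ interior-disjoint red simplices with no red point inside. At least $\Delta-d$ of them are empty. Each simplex is counted at most $\binom{d+1}2$ times.
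\end{proof}

\subsection{Grid Lemma}

The next lemma makes no assumption on blue triangles. This will allow us to apply it after projecting from red points.

\begin{lemma}[Grid Lemma]\label{lem:grid2}
For all $L$ and $\eps>0$ there is $\delta>0$ with the following property. Let $P$ be a two-colored set of $n\ge1/\delta$ points on $\Sph^2$, no three on a great circle. Suppose that $P$ has at most $\delta n^2$ empty red triangles, and that the sphere and all lunes have discrepancy at most $\delta n$. Then all but $\eps n^2$ red vertices of the dual arrangement are centers of $L$-grids.
\end{lemma}

\begin{proof}
Suppose not, and take the ultraproduct of counterexamples with $\delta\to0$. This is a configuration $P$, with $n$ infinite, to which elementary geometry applies. Normalized counting gives the Loeb probability measure on the vertices of the dual arrangement; see, for example,~\cite{ES}. The red vertices that are not centers of $L$-grids have positive measure.

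\smallskip\noindent\emph{Longitudes.}
Fix generic poles and a reference meridian. Count the points of $P\cup-P$ that are passed when going east from the reference meridian to $y$. Let $\xi(y)\in\R/2\mathbb Z$ be the standard part of this number divided by $n$. We say that $y$ is \emph{west} of $z$, and $z$ is \emph{east} of $y$, if the shorter way from the meridian of $y$ to that of $z$ leads east.

In the dual sphere we take the circle dual to the poles as the line at infinity. The other circles become lines, and the longitude of $y$ is the direction of the positive normal of the line $y$. Thus east and west record the sign with which two lines meet.

\smallskip\noindent\emph{Null sets.}
The following sets of vertices are null.
\begin{enumerate}
\item[(N0)] The endpoints of edges that meet the line at infinity.
\item[(N1)] The vertices $yz$ with $\xi(y)\equiv\xi(z)$ modulo $1$.
\item[(N2)] The vertices $yz$ such that, for some finite $K$, infinitely many other lines join $y$ to $z$ by a segment of at most $K$ edges.
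\item[(N3)] The vertices $yz$ such that $y$ and $z$ are corners of an empty red triangle.
\item[(N4)] The vertices $py$, with $p$ red, such that $y$ has a neighbor of its own color in the order around $p$. The order is taken either on all of $P$, or on the points of a lune that extends east from the meridian of $p$ to the meridian chosen for some rational value of $\xi$.
\end{enumerate}
For (N2), there are only $O(Kn^2)$ segments of at most $K$ edges. For (N4), two consecutive red points span an empty red triangle with $p$, with at most one exception. Moreover, the number of consecutive blue pairs exceeds the number of consecutive red pairs by at most the discrepancy plus $O(1)$.

Moving one step along a circle preserves the measure on directed edges. So Lemma~\ref{lem:rec} applies to the countably many functions used below, and we add its exceptions to the list. We refer to this as \emph{recurrence}.

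All degrees are $4$, so the vertices at finite distance from a null set form a null set. Fix a red vertex that is not the center of an $L$-grid and is at infinite distance from all these sets. The vertices at finite distance from it, and the lines through them, are \emph{local}. Two local lines \emph{cross} if they meet in a local vertex, and are \emph{parallel} otherwise. Only finitely many lines meet a line between two of its local vertices, since each of them meets a finite path joining these vertices. We show that the local vertices form an infinite grid, which is the desired contradiction.

Moving along the local part of a line $z$ rotates a great circle about the point $z$, and this circle never contains the poles. So the lines that cross $z$ and are west of $z$ appear in their cyclic order around $z$, without omissions. If there is one of them, then by recurrence there are infinitely many in both directions. If $z$ is red, their colors alternate by (N4). If $p,p'$ are two of them, then every point inside the triangle $zpp'$ is also one of them, and it crosses $z$ between $p$ and $p'$. The same holds with east in place of west.

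\smallskip\noindent\emph{Step 1. If $p$ and $y$ are parallel and some line $z$ crosses both, then every line that crosses $p$ also crosses $y$.}

Direct $p$ so that the segment of $z$ from $u_0=pz$ to $y$ leaves it to the left. Let this segment have $K$ edges. Direct every line $w$ parallel to $p$ so that the local part of $p$ is on its left. Let $\theta(w)\in(0,2\pi)$ be the angle from $p$ to $w$, and let $\vartheta(w)\in[0,2]$ be the same angle measured by $\xi$.

For a local vertex $u$ of $p$, consider the segment of $K$ edges that leaves $p$ to the left at $u$. Let $\Gamma(u)$ be the set of lines parallel to $p$ that meet this segment. Let $\kappa$ be the number of $w\in\Gamma(u_0)$ with $\vartheta(w)\ge\vartheta(y)$. Let $f(u)$ be the $\kappa$-th largest value of $\vartheta$ on $\Gamma(u)$, or $-1$ if $|\Gamma(u)|<\kappa$. By recurrence, infinitely many $u=pz'$ ahead of $u_0$ satisfy $f(u)\ge f(u_0)=\vartheta(y)$. Using (N2), discard the finitely many $u$ for which $z'$ meets the segment at $u_0$ or $z$ meets the segment at $u$.

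We claim that $y\in\Gamma(u)$ for all remaining $u$. Otherwise there is $y'\in\Gamma(u)\setminus\Gamma(u_0)$ with $\vartheta(y')\ge\vartheta(y)$. The lines $y,z,p,z',y'$ then support consecutive sides of a convex region, in counterclockwise order. Hence $\theta(y')<\theta(y)$, and so $\vartheta(y')=\vartheta(y)$. In particular $\theta(y)-\theta(y')<\pi$, and the region is a pentagon.

Walk along its side $y$, starting from $z$. Only finitely many of the lines that we meet leave the pentagon through the sides $z,p,z'$. Any other line leaves through $y'$, so its direction lies between those of $y'$ and $y$. After finitely many steps we meet such a line or $y'$ itself. This contradicts (N1) and proves the claim.

The mirror-image argument applies behind $u_0$. So in both directions, infinitely many segments of at most $K$ edges join $p$ to $y$, and we may choose them pairwise disjoint. They cut the strip between $p$ and $y$ into quadrilaterals whose boundary vertices are local. A line that crosses $p$ but not $y$ must pass through infinitely many of these segments, contrary to (N2). This completes Step~1. It follows that being parallel is transitive among the lines crossing a given line.

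\smallskip\noindent\emph{Step 2. Let $p,z$ be crossing red lines, with $p$ west of $z$. Then no line between them in longitude crosses both.}

Call such a line an \emph{apex}, and suppose that $y$ is one. Draw a hemisphere that contains $p$ and $z$ and is bounded by meridians as a plane, with the meridians vertical. Measure $\xi$ eastwards from $p$.

We first show the following:
\begin{quote}
$(*)$ If $w$ crosses $p$, is east of $p$, and has $\xi(w)\le\xi(y)$ for some apex $y$, then $w$ is an apex.
\end{quote}
By (N1) we have $\xi(y)<\xi(z)$, so $w$ lies between $p$ and $z$ in longitude. Suppose that $w$ is parallel to $z$. By recurrence along $z$, infinitely many $y'$ cross $z$, satisfy $\xi(y)\le\xi(y')<\xi(z)$, and lie on the same side as $w$ of the primal line $pz$. They cross $w$ by Step~1, so $\xi(y')>\xi(w)$ by (N1). Starting from $p$, they precede $w$ around $z$, because $w$ does not cross $z$. Hence they all lie in the triangle $pwz$. But this triangle contains only finitely many points, because $w$ and $z$ both cross $p$. This proves $(*)$.

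By recurrence along $p$ and by $(*)$, apexes cross $p$ on both sides of $z$. Let $r^-$ and $r^+$ be the nearest ones. A point inside the triangle $pr^\pm z$ would be a nearer apex. So these triangles are empty, and both $r^-$ and $r^+$ are blue by (N3).

Finitely many lines east of $p$ cross $p$ between $r^-$ and $r^+$. By $(*)$, each of them has a larger value of $\xi$ than both $r^-$ and $r^+$. Choose a rational meridian that separates them from $r^-$ and $r^+$. In the lune between $p$ and this meridian, $r^-$ and $r^+$ are consecutive around $p$. This contradicts (N4).

\smallskip\noindent\emph{Step 3. Suppose that a red line $z$ is crossed by a line west of it. Then all such lines are parallel to each other. The same holds with east in place of west.}

Let $p,b,p'$ be three consecutive ones, with $p$ and $p'$ red. If $p$ and $p'$ crossed, the one nearer to $z$ in longitude would be an apex for the other one and $z$. So they are parallel. By (N3) the triangle $zpp'$ is not empty, so it contains $b$. Thus $b$ lies in longitude between $z$ and the more western of $p,p'$. It is parallel to that line by Step~2, and hence to both by Step~1. Transitivity finishes the step.

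\smallskip\noindent\emph{Step 4. The lines crossing a red line $p$ are all east of $p$ or all west of $p$.}

Otherwise $p$ is crossed by a red line $z$ east of it and by a red line $r$ west of it. Let $p,b,p'$ be consecutive as in Step~3, so that $b$ lies in the triangle $zpp'$. By Step~1, $r$ crosses $p'$. If one line meets two parallel lines with the same sign, then so does every line that crosses both. So $p'$, like $p$, is east of $r$.

By (N3) the triangle $rpp'$ contains a point $b'$. By Step~3 at $r$, the line $b'$ is parallel to $p$ and $p'$, and it runs between them. By Step~1 it crosses $z$ between them, with the same sign as $p$. Hence $b'=b$. So $b$ lies in both triangles $zpp'$ and $rpp'$, and therefore $z$ and $r$ are on the same side of the great circle through $p$ and $p'$.

On the other hand, the lines $z$ and $r$ cross the line $p$ with opposite signs. So they have opposite signs at every nonlocal vertex of $p$, and in particular where $p$ meets $p'$. This is a contradiction.

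\smallskip
Now let $pz$ be the fixed red vertex. By Steps 3 and 4, the lines crossing $p$ are mutually parallel, meet $p$ with one sign, and alternate in color. The same holds for $z$. By Step~1, each line of one family is crossed exactly by the lines of the other family. So the local vertices form an infinite grid.
\end{proof}

\begin{lemma}[Generalized Grid Lemma]\label{lem:grid}
Consider a sequence of two-colored sets in $\R^d$ with $n\to\infty$ and $M(S)=o(n^d)$. Then there are $n/2+o(n)$ red points. For every fixed $L$, all but $o(n^d)$ red vertices of the dual arrangement are centers of $L$-grids.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:disc}, all convex sets have discrepancy $o(n)$. For all but $o(n^{d-2})$ red sets $Q$, the projection from $Q$ has $o(n^2)$ empty red triangles. We may assume that $L$ is even. By Lemma~\ref{lem:grid2}, all but $o(n^d)$ red vertices are centers of $2L$-grids in each of the $\binom d2$ two-dimensional sections through them. Degrees are bounded, so all but $o(n^d)$ red vertices $\phi$ have this property together with all red vertices within distance $dL$.

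For such a vertex $\phi$, let $v_i(s)$ be the spheres met along the $i$-th circle through $\phi$. Two steps along this circle lead to a red vertex. The planar grids show that the same $d$ sequences are met there, with the $i$-th one shifted by two. Repeating this, we find a vertex on $v_1(s_1),\dots,v_d(s_d)$ for all even $s_1,\dots,s_d\in[-L,L]$. The $d$ circles through each of these vertices meet the same sequences.

For even $s_1,\dots,s_d\in[-L,L-2]$, consider the spherical polytope on which every $v_i(s_i)$ is nonpositive and every $v_i(s_i+2)$ is nonnegative. We have found $2^d$ of its vertices, and all the edges at these vertices join them to each other. So the polytope is a combinatorial cube. A sphere that cuts it must cut one of its edges. Hence that sphere is some $v_i(s_i+1)$, which cuts exactly the edges in direction $i$. So the polytope splits into $2^d$ cubes, as required.
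\end{proof}

\section{Empty Monochromatic Simplices in $k$-Colored Point Sets}\label{sec:k}

In this section $R$ is the largest color class and $r=|R|\ge n/k$. There are at most $(k-1)r$ points of other colors.

\begin{theorem}\label{thm:kd}
Let $3\le k\le d$. Every $k$-colored set of $n$ points in general position in $\R^d$ spans $\Omega(n^{d-1})$ empty monochromatic $d$-simplices.
\end{theorem}

\begin{proof}
For a ridge $\rho\subset R$, consider the simplices counted in Lemma~\ref{lem:ridge}. They contain no point of $R$ in their interiors, and each of the at most $(d-1)r$ other points lies in at most one of them. So at least
\[ r-d(d+1)-\sum_{v\in\rho}h(\rho\setminus\{v\}) \]
of them are empty.

Sum over all $\binom r{d-1}$ ridges. Each set $Q$ of $d-2$ points lies in at most $r$ ridges. By the Upper Bound Theorem, the terms $h(\cdot)$ therefore add up to $O(r^{1+\lfloor d/2\rfloor})$, which is $o(r^d)$ for $d\ge3$. So the sum is $\Omega(r^d)$. A simplex shares $d-2$ or more points with only $O(r)$ ridges, so there are $\Omega(r^{d-1})$ distinct empty simplices.
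\end{proof}

For more colors we allow a simplex to miss several points of the ridge.

\begin{theorem}\label{thm:many}
Let $1\le j<d$ and $(k-1)(j+1)<t(d,j)$. Every $k$-colored set of $n$ points in general position in $\R^d$ spans $\Omega(n^{d-j})$ empty monochromatic $d$-simplices. The hypothesis holds if $k\le c_jd^{\,j}/(j+1)$. It also holds if $j\le(d+1)/7$ and $k\le2^{j/2}/(j+1)$.
\end{theorem}

\begin{proof}
Fix a ridge $\rho\subset R$. A \emph{window} consists of $j+2$ points that are consecutive in the cyclic order of $R\setminus\rho$. The angles of all windows add up to $2\pi(j+1)$. So $r-O(1)$ windows span wedges of angle less than $\pi$.

For each of these, let $X$ be the union of $\rho$ and the window. Then $|X|=d+1+j$, and $\Conv(X)$ lies in the wedge and contains no other point of $R$. By Lemma~\ref{lem:gale}, $X$ has a triangulation with at least $t(d,j)$ simplices. A point of another color lies in at most $j+1$ of the wedges. So these triangulations contain, with multiplicity, at least
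\[ t(d,j)\,(r-O(1))-(j+1)(k-1)r=\Omega(r) \]
empty simplices.

Summing over the ridges gives $\Omega(r^d)$. Each simplex lies in at most $r^j$ sets $X$, and each $X$ arises from $O(1)$ ridges. This proves the bound. The last two claims follow from the definition of $t(d,j)$.
\end{proof}

\section{Empty Monochromatic Simplices in Two-Colored Point Sets}\label{sec:two}

Throughout this section we assume, for a contradiction, that there is a sequence of two-colored sets in $\R^d$ with $n\to\infty$ and $M(S)=o(n^d)$.

\subsection{Cubes}

A \emph{cube} is a cell $C$ that is a unit cube of some grid. Its opposite facets form $d$ \emph{pairs} $(a_i,b_i)$. The point $a_i$ is negative on $C$, the point $b_i$ is positive on $C$, and the two have different colors. Let $\Pi(C)$ be the set of these $2d$ points.

The \emph{bottom} vertex of $C$ is the hyperplane through all $a_i$, and the \emph{top} vertex is the hyperplane through all $b_i$. Both support $\Pi(C)$, so $\Pi(C)$ is in convex position. Every other point of $S$ is positive at the top vertex or negative at the bottom vertex, so it lies outside $\Conv(\Pi(C))$. We call $C$ \emph{maximal} if no further point of $S$ can be added to $\Pi(C)$ while keeping convex position. In the plane, such quadrilaterals are close to the empty wedges studied in~\cite{PRS}.

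\begin{lemma}\label{lem:max}
All but $o(n^d)$ cubes are maximal.
\end{lemma}

\begin{proof}
If $C$ is not maximal, add a point $y$ for which $\Conv(\Pi(C)\cup\{y\})$ is minimal. This hull contains no further point of $S$. The $d$ points of $\Pi(C)$ with the color of $y$ span an empty monochromatic simplex together with $y$. They also define a vertex of $C$, so each simplex arises from $O(1)$ cubes.
\end{proof}

\begin{lemma}\label{lem:beyond}
Let $C$ be a maximal cube with pairs $(a_i,b_i)$, and let $C'$ be a cube with the same pairs in all directions except possibly $j$. Let $y\in S\setminus\Pi(C)$ be positive on $C$. Suppose that $y$, $a_j$ and $b_j$ are nonpositive at the top vertex of $C'$. Then $y$ lies strictly beyond every facet of $\Conv(\Pi(C))$ that contains $b_j$.

The same holds with the signs reversed, the bottom vertex of $C'$, and the facets that contain $a_j$.
\end{lemma}

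\begin{proof}
Consider the set $\Pi(C)\cup\{y\}$. The bottom vertex of $C$ supports it at all $a_i$. The top vertex of $C'$ supports it at all $b_i$ with $i\ne j$. The point $y$ is extreme as well. By maximality, $b_j$ is not extreme. So no facet through $b_j$ has $y$ on its inner side.
\end{proof}

The next proof is a standard degree argument from linear complementarity.

\begin{lemma}\label{lem:facet}
For every cube $C$ and all $j\ne l$, some facet of $\Conv(\Pi(C))$ consists of $a_j$, $b_j$ and one point of each pair other than the $j$-th and the $l$-th.
\end{lemma}

\begin{proof}
The vertex of $C$ through points $c_i\in\{a_i,b_i\}$ is a multiple of the functional $\det(\hat c_1,\dots,\hat c_d,\cdot)$. The sign of the factor does not change along an edge, since $b_i$ is positive at one end and $a_i$ is negative at the other. So $\det(\hat c_1,\dots,\hat c_d,\hat b_j)$ has the same sign for all choices with $c_j=a_j$. By multilinearity, it stays nonzero when each $c_i$ with $i\ne j$ ranges over the segment $a_ib_i$.

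On the $(d-1)$-dimensional space of affine functions $\ell$ that vanish at $a_j$ and $b_j$, define
\[ \Phi(\ell)=\big(\min\{\ell(a_i),\ell(b_i)\}\big)_{i\ne j}\in\R^{d-1}. \]
Consider the linear homotopy from $\Phi$ to the isomorphism $\ell\mapsto(\ell(b_i))_{i\ne j}$. Each of its values has the form $(\ell(c_i))_{i\ne j}$ with $c_i$ on the segment $a_ib_i$, so it vanishes only for $\ell=0$. Hence the positively homogeneous map $\Phi$ has degree $\pm1$ and is onto. A preimage of the $l$-th unit vector defines the required facet.
\end{proof}

From now on we name a vertex by an ordered tuple $\sigma=(v_1,\dots,v_d)$ of its points, such that each $y$ has the sign of $\det(\hat v_1,\dots,\hat v_d,\hat y)$. Every vertex has $d!/2$ names. If $\sigma$ is the center of a grid, we write $v_i^\pm=v_i(\pm1)$. A red tuple $\sigma$ is \emph{regular} if the following hold.
\begin{itemize}
\item It is the center of a $1$-grid whose $2^d$ cubes are maximal.
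\item For all $j\ne l$ and both signs, $(\sigma\setminus\{v_l\})\cup\{v_j^\pm\}$ spans a facet of $\Conv(\Pi(C))$ for one of these cubes $C$.
\end{itemize}

\begin{lemma}\label{lem:regular}
All but $o(n^d)$ red tuples are regular.
\end{lemma}

\begin{proof}
Fix $L$. By Lemmas~\ref{lem:grid} and~\ref{lem:max}, all but $o(n^d)$ red tuples are centers of $2L$-grids whose cubes are all maximal. For $d=2$ the second condition now follows from Lemma~\ref{lem:facet}. Let $d\ge3$, and fix $j$, $l$ and a sign.

In an $L$-grid of maximal cubes, consider the layer of the $(2L)^{d-2}$ cubes that have the pairs $\{v_j,v_j^\pm\}$ and $\{v_l,v_l^+\}$. Lemma~\ref{lem:facet} assigns to each of them a set $Q$, with one point from each remaining direction, such that $Q\cup\{v_j,v_j^\pm\}$ spans a facet.

Different cubes receive different sets $Q$. Otherwise, for some $v_i(s)\in Q$, one of the two cubes contains $v_i(s-1)$ and the other contains $v_i(s+1)$. Both points then lie on the same side of the facet as $v_l$. This contradicts Lemma~\ref{lem:beyond}, applied in direction $i$ to the first cube, its successor, and $y=v_i(s+1)$.

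Thus all but $O(L^{d-3})$ of the $(2L+1)^{d-2}$ possible sets $Q$ occur. So the layer contains $O(L^{d-3})$ red tuples that violate the second condition for the fixed $j$, $l$ and sign. Conversely, the center of a $2L$-grid of maximal cubes lies in $\Omega(L^{d-2})$ such layers, namely those centered at its even shifts. Hence there are $O(n^d/L)+o(n^d)$ violating tuples, and $L$ is arbitrary.
\end{proof}

\subsection{Tubes}

Two regular tuples belong to the same \emph{$j$-tube} if they agree outside position $j$ and have the same $v_i^+$ and $v_i^-$ for all $i\ne j$. Let $T_j(\sigma)$ be the size of the $j$-tube of $\sigma$.

\begin{lemma}\label{lem:tube}
Consider a $j$-tube with common ridge $\rho$. Let $z_1,\dots,z_T$ be the points in position $j$, with grid neighbors $z_s^\pm$. All these points lie in a wedge around $\rho$ of angle less than $\pi$. Number the $z_s$ in their order in this wedge, and let $Y$ consist of the points of $S\setminus\rho$ from $z_1^-$ to $z_T^+$.
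\begin{enumerate}
\item[(a)] For every $v_l\in\rho$, the segments $z_sz_s^\pm$ are edges of the convex hull of $Y$ in the projection from $\rho\setminus\{v_l\}$.
\item[(b)] The points $z_1,\dots,z_T$ are in convex position in $\R^d$.
\item[(c)] If $s<s'<s''$, then $z_{s'}$ lies inside the simplex spanned by $\rho\cup\{z_s,z_{s''}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
As the point in position $j$ runs through the cyclic order around $\rho$, the corresponding vertex runs around the circle of $\rho$. In this order, $z_s^-$ and $z_s^+$ are the predecessor and the successor of $z_s$. At the vertices belonging to $z_s$ and $z_s^\pm$, every $v_i^+$ with $i\ne j$ is positive and every $v_i^-$ is negative. So these vertices lie on an arc of length less than $\pi$, and $Y$ contains none of the points $v_i^\pm$.

Fix $s$, $l$ and a sign, and put $g=\{z_s,z_s^\pm\}$. Regularity gives a cube $C$ for which $(\rho\setminus\{v_l\})\cup g$ spans a facet. Let $y\in Y$ come after $g$. Apply Lemma~\ref{lem:beyond}, where $C'$ has the $j$-th pair $(z_T,z_T^+)$ and shares its other pairs with $C$. This cube exists because $z_T$ belongs to the tube. If $y$ comes before $g$, use the pair $(z_1^-,z_1)$ and reverse the signs. In both cases the hyperplane of the facet strictly separates $y$ from $v_l$. This proves (a) and (b).

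For (c), the order in the wedge gives $\hat z_{s'}=\alpha\hat z_s+\gamma\hat z_{s''}+\sum_{l\ne j}\beta_l\hat v_l$ with $\alpha,\gamma>0$. Take the affine function that vanishes on $(\rho\setminus\{v_l\})\cup\{z_{s'},z_{s'}^+\}$ and is positive at $v_l$. It is negative at $z_s$ and $z_{s''}$. Hence $\beta_l>0$ for every $l$.
\end{proof}

We bound the number of hull edges by Sz\'ekely's method~\cite{Sze}.

\begin{lemma}\label{lem:hulls}
Let $P\subset\Sph^2$ consist of at most $n$ points, no three on a great circle, and let $K_1,\dots,K_N$ be open lunes. The convex hulls $H_i$ of the sets $P\cap K_i$ have $O(n^{2/3}N^{2/3}+n)$ distinct edges in total.
\end{lemma}

\begin{proof}
Every component of $\partial H_1\setminus H_2$ contains a vertex of $H_1$, and this vertex lies outside $K_2$. The set $\partial H_1\setminus K_2$ is a union of at most two arcs, both disjoint from $H_2$. So there are at most two components, and the edges of $H_1$ and $H_2$ cross at most four times. The graph formed by all the edges thus has $O(N^2)$ crossings. Apply the Crossing Lemma.
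\end{proof}

\begin{lemma}\label{lem:long}
Fix $\eps\in(0,1)$. For large $n$, all but $O(\eps n^d)$ red tuples $\sigma$ are regular and satisfy $T_1(\sigma)\ge\eps^2n$. The implied constant depends only on $d$.
\end{lemma}

\begin{proof}
For regular $\sigma$ and $i\ne j$, let $m_{ij}^\pm(\sigma)$ count the regular tuples that agree with $\sigma$ outside position $j$ and have the same $v_i^\pm$. Let $m(\sigma)$ be the minimum of these numbers over $i$, $j$ and the sign. By Lemmas~\ref{lem:grid} and~\ref{lem:regular}, for every fixed $L$ all but $o(n^d)$ red tuples are centers of $2L$-grids whose red vertices are all regular. These tuples have $m(\sigma)\ge L$. Below, $\mu$ runs over the powers of two.

\smallskip\noindent(1) \emph{Only $O(\eps n^d)$ tuples have $T_j(\sigma)<\eps\,m(\sigma)$ for some $j$.}

Fix $j$, the points $\rho$ outside position $j$, and $\mu$. Let $\Sigma$ be the set of regular tuples on $\rho$ with $\mu\le m(\sigma)<2\mu$. Let $N_i^\pm$ be the number of values that $v_i^\pm$ takes on $\Sigma$. Then
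\[ N_i^\pm\le\sum_{\sigma\text{ on }\rho,\ \ m_{ij}^\pm(\sigma)\ge\mu}\frac1{m_{ij}^\pm(\sigma)}. \]

Consider the $2$-sphere common to $\rho\setminus\{v_i\}$. The tuples of $\Sigma$ lie on the circle $v_i$. From each of them an edge of the arrangement leaves this circle, always to the same side, and ends on the circle $v_i^\pm$. Form the arrangement of these $N_i^\pm$ circles, and set aside the $O(N_i^\pm)$ tuples that lie on one of them. Each remaining edge lies in a face met by $v_i$ and ends on a side of that face. The edges do not cross, so those that end on the same side of the same face start at consecutive tuples. By the Zone Theorem, $\Sigma$ splits into $O(N_i^\pm)$ intervals on which $v_i^\pm$ is constant.

It follows that $\Sigma$ meets $O(\sum_{i,\pm}N_i^\pm)$ different $j$-tubes. Those of size less than $2\eps\mu$ contain $O(\eps\mu\sum_{i,\pm}N_i^\pm)$ tuples. Now sum over $\mu$, $\rho$ and $j$. Since $\sum_{\mu\le m}\mu/m\le2$ for every $m$, the total is $O(\eps n^d)$.

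\smallskip\noindent(2) \emph{The number of tuples with $\mu\le m(\sigma)<2\mu$ and $T_i(\sigma)\ge\eps\mu$ for all $i$ is}
\[ O\big(\eps^{-2/3}\mu^{-1/3}n^d+\mu n^{d-1}\big). \]

Fix $i$, $j$ and the sign for which $m_{ij}^\pm(\sigma)=m(\sigma)$. Fix also the points $Q$ outside positions $i$ and $j$, and let $I$ be the number of tuples in question with these data. Each of them determines the segment $v_iv_i^\pm$ in the projection from $Q$. A segment belongs to fewer than $2\mu$ of the tuples, and these lie in different $i$-tubes. By Lemma~\ref{lem:tube}(a), it is a hull edge of the set $Y$ of each of these tubes. Each such $Y$ is cut out by an open lune.

At most $n^2/(\eps\mu)$ tubes are involved. Keep each of them independently with probability $1/(2\mu)$. The expected number of segments that belong to a kept tube is at least $I/(4\mu)$. The expected number of kept tubes is at most $n^2/(\eps\mu^2)$. Lemma~\ref{lem:hulls} and Jensen's inequality give
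\[ \frac I\mu=O\Big(n^{2/3}\Big(\frac{n^2}{\eps\mu^2}\Big)^{2/3}+n\Big). \]
Summing over $Q$, $i$, $j$ and the sign proves (2).

\smallskip
Take $L\ge\eps^{-5}$ and sum (2) over $L/2\le\mu\le\eps n$. The total is $O(\eps n^d)$. Together with (1), this shows that all but $O(\eps n^d)$ red tuples satisfy $m(\sigma)>\eps n$ and $T_1(\sigma)\ge\eps\,m(\sigma)$.
\end{proof}

\begin{theorem}\label{thm:two}
Let $d\ge2$. Every two-colored set of $n$ points in general position in $\R^d$ spans $\Omega(n^d)$ empty monochromatic $d$-simplices. This bound is best possible.
\end{theorem}

\begin{proof}
The upper bound is that of~\cite{BF}. If the lower bound fails, then the assumption of this section holds. There are $\Omega(n^d)$ red tuples by Lemma~\ref{lem:grid}. So for a small constant $\eps_0$, Lemma~\ref{lem:long} gives a tube of size at least $\eps_0^2n$. By Lemma~\ref{lem:tube}(b), it yields a set $A$ of at least $\eps_0^2n$ red points in convex position.

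Let $\eps>0$. There are at most $n^{d-1}/\eps^2$ different $1$-tubes of size at least $\eps^2n$. By Lemma~\ref{lem:tube}(c), each of them contains at most two tuples with all their points in $A$. By Lemma~\ref{lem:long}, only $O(\eps n^d)$ red tuples lie outside these tubes. Counting the tuples in $A$, we obtain
\[ (1-o(1))\,\eps_0^{2d}n^d\ \le\ 2n^{d-1}/\eps^2+O(\eps n^d). \]
This is false when $\eps$ is small in terms of $\eps_0$ and $n$ is large.
\end{proof}

\section{Conclusions}

For two colors, Theorem~\ref{thm:two} determines the order of the minimum number of empty monochromatic simplices in every dimension. Its proof uses compactness and gives no explicit constant. For $3\le k\le d$, Theorem~\ref{thm:kd} is within a factor $n$ of the upper bound, and we were not able to close this gap. The argument for two colors does not carry over, because Lemma~\ref{lem:grid2} needs a color that occupies half of the points.

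\begin{problem}
Is $M(S)=\Omega(n^d)$ for all $3\le k\le d$? In particular, does every three-colored set in general position in $\R^3$ span $\Omega(n^3)$ empty monochromatic tetrahedra?
\end{problem}

It is conjectured in~\cite{A14} that, in each fixed dimension $d\ge3$, any constant number of colors leaves an empty monochromatic simplex in a large set. It is also conjectured there that triangulations of superlinear size always exist. Theorems~\ref{thm:many} and~\ref{thm:tri} move the number of colors and the number of simplices per point from linear to exponential in $d$. Both conjectures remain open.

\begin{thebibliography}{99}

\bibitem{A09} O.~Aichholzer, R.~Fabila-Monroy, D.~Flores-Pe\~naloza, T.~Hackl, C.~Huemer, and J.~Urrutia. Empty monochromatic triangles. \emph{Comput. Geom.} 42 (2009), 934--938.

\bibitem{A14} O.~Aichholzer, R.~Fabila-Monroy, T.~Hackl, C.~Huemer, and J.~Urrutia. Empty monochromatic simplices. \emph{Discrete Comput. Geom.} 51 (2014), 362--393. arXiv:1210.7043.

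\bibitem{AS} O.~Astudillo-Marb\'an and O.~Sol\'e-Pi. There are many 5-holes. arXiv:2603.18484, 2026.

\bibitem{BF} I.~B\'ar\'any and Z.~F\"uredi. Empty simplices in Euclidean space. \emph{Canad. Math. Bull.} 30 (1987), 436--445.

\bibitem{B26} B.~B. Bhattacharya, S.~Das, S.~S. Islam, A.~Mohapatra, I.~Paul, and S.~Sen. On the number of almost empty monochromatic triangles. arXiv:2601.18951, 2026.

\bibitem{DRS} J.~A. De Loera, J.~Rambau, and F.~Santos. \emph{Triangulations: Structures for Algorithms and Applications}. Springer, 2010.

\bibitem{DHKS} O.~Devillers, F.~Hurtado, G.~K\'arolyi, and C.~Seara. Chromatic variants of the Erd\H{o}s--Szekeres theorem on points in convex position. \emph{Comput. Geom.} 26 (2003), 193--208.

\bibitem{ES} G.~Elek and B.~Szegedy. A measure-theoretic approach to the theory of dense hypergraphs. \emph{Adv. Math.} 231 (2012), 1731--1772.

\bibitem{For} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65 (2002), 612--625.

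\bibitem{KM} M.~Katchalski and A.~Meir. On empty triangles determined by points in the plane. \emph{Acta Math. Hungar.} 51 (1988), 323--328.

\bibitem{Mat} J.~Matou\v{s}ek. \emph{Lectures on Discrete Geometry}. Springer, 2002.

\bibitem{PT} J.~Pach and G.~T\'oth. Monochromatic empty triangles in two-colored point sets. \emph{Discrete Appl. Math.} 161 (2013), 1259--1261.

\bibitem{PRS} R.~Pinchasi, R.~Radoi\v{c}i\'c, and M.~Sharir. On empty convex polygons in a planar point set. \emph{J. Combin. Theory Ser. A} 113 (2006), 385--419.

\bibitem{Sob} P.~Sober\'on. Blocking codimension-one simplices on the moment curve. arXiv:2608.09829, 2026.

\bibitem{Sze} L.~A. Sz\'ekely. Crossing numbers and hard Erd\H{o}s problems in discrete geometry. \emph{Combin. Probab. Comput.} 6 (1997), 353--358.

\end{thebibliography}
\end{document}
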